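# Fisher–Hartwig and Basor–Tracy asymptotics for block Toeplitz determinants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We obtain a complete asymptotic expansion of block Toeplitz determinants whose symbols have finitely many singularities of combined power and jump type. The matrix exponents need not commute or be small. There is no condition on the jumps, the winding number or the partial indices. The powers of the matrix size are given explicitly by the eigenvalues of two monodromy matrices at each singularity. For symbols with positive definite real part the leading coefficient is nonzero. We also extend the Cafasso–Wu tau function identity to singular symbols.

## 1. Introduction

For an integrable function $\varphi:\mathbb T\to\mathbb C^{m\times m}$, put $T_N(\varphi)=(\varphi_{k-l})_{k,l=0}^{N-1}$ and $D_N(\varphi)=\det T_N(\varphi)$.

### Known results

For smooth invertible $\varphi$ whose determinant has winding number zero, Widom [W] proved that $D_N/G^N$ converges, where $G$ is the geometric mean of $\det\varphi$. Cafasso and Wu [CW] identified the limit with the Sato–Segal–Wilson tau function [SW]; see also [CGL].

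For *scalar* symbols with singularities $|z-z_j|^{2\alpha_j}(-z/z_j)^{\beta_j}$, Fisher and Hartwig conjectured that $D_N\sim EG^NN^{\sum(\alpha_j^2-\beta_j^2)}$. After work of Widom, Basor, and Böttcher and Silbermann, Ehrhardt [E] proved this for nondegenerate parameters with $|\operatorname{Re}(\beta_j-\beta_k)|<1$. In general one must sum over several choices of the $\beta_j$. This was conjectured by Basor and Tracy [BT] and proved by Deift, Its and Krasovsky [DIK].

For *matrix* symbols, the best general result I know is due to Basor, Ehrhardt and Virtanen [BEV]. It covers piecewise $C^{1+\varepsilon}$ symbols with jumps only, with all jump exponents in $|\operatorname{Re}\beta|<1/2$ and with index zero. They write that the block analogue of Ehrhardt's range, or of the Basor–Tracy asymptotics, "seems currently out of reach". They add that it is unclear what the block analogue of a zero or pole singularity should be. The prediction results of [IKP] cover positive symbols with one scalar power singularity.

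This paper addresses all three problems raised in [BEV].

### The symbols

Fix a closed discrete additive semigroup $\Gamma\subset[0,\infty)$ containing $0$ and $1$, for example $\mathbb Z_{\ge0}$. A smooth function on $(0,\delta)$ is *polyhomogeneous* if it has an asymptotic expansion
$$c_0+\sum_{\gamma\in\Gamma\setminus\{0\}}x^\gamma p_\gamma(\log x),\qquad x\to0,$$
with polynomials $p_\gamma$, which may be differentiated termwise any number of times.

Fix distinct points $z_1,\dots,z_r\in\mathbb T$, with $r\ge1$. A *Fisher–Hartwig (FH) symbol* is a smooth map $\varphi:\mathbb T\setminus\{z_j\}\to GL_m(\mathbb C)$ such that, for small $\theta\neq0$,
$$\varphi(z_je^{i\theta})=L_j(\theta)\,|\theta|^{P_j}\,C_j(\theta)\,|\theta|^{Q_j}\,R_j(\theta). \tag{1}$$
Here:

- $L_j$ and $R_j$ are smooth and invertible near $0$.
- $C_j(\pm x)$ are polyhomogeneous, with invertible limits $C_j^\pm$.
- The eigenvalues of the matrices $P_j,Q_j$ have real part $>-1/2$.

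This class contains the scalar FH symbols and all piecewise smooth invertible symbols. By the Smith form, it also contains all real-analytic symbols with $\det\varphi\not\equiv0$.

Define two monodromy matrices
$$M_j=e^{-i\pi Q_j}(C_j^+)^{-1}e^{i\pi P_j}C_j^-,\qquad \tilde M_j=e^{i\pi Q_j}(C_j^+)^{-1}e^{-i\pi P_j}C_j^-,$$
and number their eigenvalues with multiplicity. A *representation* of $\varphi$ is an array $\nu=(a_{jk},b_{jk})_{j\le r,\,k\le m}$ of complex numbers with the following properties.

1. $e^{2\pi ia_{jk}}$ and $e^{2\pi ib_{jk}}$ are the $k$-th eigenvalues of $M_j$ and $\tilde M_j$.
2. $\sum_ka_{jk}-\frac12\operatorname{tr}(P_j-Q_j)=\sum_kb_{jk}+\frac12\operatorname{tr}(P_j-Q_j)=:\beta_j$.
3. $\det\varphi=e^{V}\prod_j|z-z_j|^{\operatorname{tr}(P_j+Q_j)}(-z/z_j)^{\beta_j}$, with $V$ continuous on $\mathbb T$ and $|\arg(-z/z_j)|<\pi$.

Both sides of condition 2 are values of $\frac1{2\pi i}\log(\det C_j^-/\det C_j^+)$, and condition 3 fixes $\sum_j\beta_j$. So the representations form a coset of the lattice
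$$\mathcal L=\Big\{\mathbf n=(n_{jk},\tilde n_{jk})\in\mathbb Z^{2rm}:\ \sum_kn_{jk}=\sum_k\tilde n_{jk}=:n_j,\ \ \sum_jn_j=0\Big\}.$$
Using normalized measure on $\mathbb T$, put
$$G_\nu=\exp\int_{\mathbb T}V,\qquad \Omega_\nu=\frac12\sum_j\Big(\operatorname{tr}P_j^2+\operatorname{tr}Q_j^2-\sum_k(a_{jk}^2+b_{jk}^2)\Big). \tag{2}$$
Then $G_{\nu+\mathbf n}=G_\nu\prod z_j^{n_j}$, and every $|G_\nu|$ equals $|G|:=\exp\int\log|\det\varphi|$. Call $\nu$ *dominant* if $\operatorname{Re}\Omega_\nu$ takes its maximal value $\Omega^*$.

### Results

**Theorem 1.** Let $\varphi$ be an FH symbol.

(a) There are polynomials $p_{\nu,\gamma}$ such that, for every $K$,
$$D_N(\varphi)=\sum_{\substack{\nu,\ \gamma\in\Gamma\\ \operatorname{Re}\Omega_\nu-\gamma\ge-K}}G_\nu^N\,N^{\Omega_\nu-\gamma}\,p_{\nu,\gamma}(\log N)+O(|G|^NN^{-K}). \tag{3}$$

(b) For some $\varepsilon>0$,
$$D_N(\varphi)=\sum_{\nu\text{ dominant}}E_\nu\,G_\nu^N\,N^{\Omega_\nu}+O(|G|^NN^{\Omega^*-\varepsilon}).$$
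The $E_\nu$ are constants if the dominant pairs $(G_\nu,\Omega_\nu)$ are distinct. If $k$ of these pairs coincide, their joint coefficient is a polynomial in $\log N$ of degree less than $k$.

(c) Let $\nu$ be any representation of $\varphi$. There is a holomorphic family of FH symbols from $I$ to $\varphi$ along which the zero representation continues analytically to $\nu$. Along this continuation, the coefficient of $G_\nu^NN^{\Omega_\nu}$ is holomorphic off a discrete set and is not identically zero. In particular, it is nonzero for symbols arbitrarily close to $\varphi$.

For $m=1$ and $P_j=Q_j=\alpha_j$, part (b) has the Basor–Tracy form. For $P_j=Q_j=0$ and principal logarithms, (2) gives the exponent of [BEV].

There is a single dominant term if some $\nu$ satisfies
$$|\operatorname{Re}a_{jk}-c-c_j|<\tfrac12,\qquad|\operatorname{Re}b_{jk}-c+c_j|<\tfrac12$$
for all $j,k$ and some real $c,c_j$. This is the block form of Ehrhardt's condition.

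As in Widom's theorem, coefficients can vanish at special symbols. The next result excludes this in the positive case. Write $\operatorname{Re}C=(C+C^*)/2$.

**Theorem 2.** Suppose that $\operatorname{Re}\varphi>0$ off the $z_j$, and that $L_j=R_j^*$, $P_j=Q_j^*$ and $\operatorname{Re}C_j^\pm>0$. Then the principal logarithms form the only dominant representation, and
$$D_N(\varphi)=E(\varphi)\,G^NN^{\Omega}\,(1+O(N^{-\varepsilon})),\qquad E(\varphi)\ne0 .$$

Let $\Pi_+$, $\Pi_-$ and $\Pi_N$ project onto the Fourier modes $k\ge0$, $k<0$ and $0\le k<N$.

**Theorem 3.** In Theorem 2, assume also that the eigenvalues of the $Q_j$ have real part $<1/2$. Let $W=\varphi\mathcal X$, where $\mathcal X$ is the closure of $\mathbb C^m[z]$ in $L^2(\operatorname{Re}\varphi)$. For each polynomial $p$ there is a unique $w\in W$ with $\Pi_+w=p$; put $h_Wp=\Pi_-w$. If $g$ is holomorphic and invertible near the closed unit disc, the leading coefficient for $g^{-1}\varphi$ is
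$$E(g^{-1}\varphi)=\tau_W(g)\,E(\varphi),\qquad\tau_W(g)=\det(I+\Pi_+g\,\Pi_+g^{-1}h_W).$$

Here $\tau_W$ is given by the Segal–Wilson formula used in [CW].

**Examples.** Let $\varphi=\Delta\left(\begin{smallmatrix}1&c\\c&1\end{smallmatrix}\right)\Delta$, where $\Delta=\operatorname{diag}(|1-z|^{d_1},|1-z|^{d_2})$, $d_k>-1/2$ and $-1<c<1$. For $d_k<0$ this is the spectral density of a bivariate long-memory process. Theorem 2 gives $D_N\sim E(1-c^2)^NN^\Omega$, with $E>0$ and
$$\Omega=d_1^2+d_2^2+\frac2{\pi^2}\operatorname{arsinh}^2\frac{c\,\sin\frac\pi2(d_1-d_2)}{\sqrt{1-c^2}}.$$

As a check on (2), take $\varphi=(I-zP)(I-z^{-1}Q)$ with rank-one idempotents $P,Q$. Then $M_1=\tilde M_1=I$ and $\Omega^*=1$. A direct calculation gives $D_N=1+N\operatorname{tr}PQ$.

**Scope.** We assume more smoothness than [BEV]. We do not evaluate the $E_\nu$ in closed form, as [E] and [DIK] do for $m=1$.

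**Method.** We prove (3) directly only for symbols near the identity (§5). For all symbols we prove a crude polynomial bound (§3). A harmonic measure argument (§4) then carries the expansion to all symbols. It loses a fixed fraction of the order of accuracy, which is harmless because the expansion holds to all orders.

Continuation in parameters was used in the scalar case by Ehrhardt [E]. The integral equations in §5.3 are those behind the Borodin–Okounkov identity [BW]. The expansion in minors in §5.4 follows an idea of [GL, CGL].

## 2. Families of symbols

Choose real functions $\ell_j$ with disjoint supports, smooth off $z_j$ and equal to $\log|\theta|$ near $z_j$. Every FH symbol can be written as
$$\varphi=LCR,\qquad L=e^X\exp\sum_j\ell_jP_j,\qquad R=\Big(\exp\sum_j\ell_jQ_j\Big)e^Y .$$
Here $X,Y$ are smooth on $\mathbb T$. The function $C$ is smooth off the $z_j$, is polyhomogeneous on each side of each $z_j$, and has a bounded inverse. To see this, choose $X,Y$ with $e^X=L_j$ and $e^Y=R_j$ near $z_j$, and solve for $C$.

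The data $\mathbf x=(X,Y,P_j,Q_j,C)$ form an open set $\mathcal D$ in a complex vector space with the supremum norm. It is connected, because the arcs between the $z_j$ are contractible and $GL_m(\mathbb C)$ is connected.

Let $\mathcal D'\subset\mathcal D$ be the set where all $M_j,\tilde M_j$ have simple spectrum. Their discriminants are holomorphic on $\mathcal D$ and are nonzero polynomials in $C_j^-$. Hence $\mathcal D'$ is open, dense and connected, and every point of $\mathcal D$ is the endpoint of a segment otherwise lying in $\mathcal D'$.

A *family* is a polynomial map $t\mapsto\mathbf x(t)$ with
$$\mathbf x(0)=(0,0,0,0,I),\qquad\mathbf x([0,1])\subset\mathcal D,\qquad\mathbf x(1/2)\in\mathcal D'.$$
We write $\varphi_t$ for its symbols. Every path in $\mathcal D$ starting at $\mathbf x(0)$ is a uniform limit of families with the same endpoints. Near $[0,1]$, a family lies in $\mathcal D'$ except at finitely many $t$.

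## 3. A polynomial bound

**Proposition 4.** Let $\mathbf x(t)$ be polynomial in $t$. On any compact set of $t$ where $\mathbf x(t)\in\mathcal D$, there is a constant $c$ with $|D_N(\varphi_t)|\le cN^c|G(t)|^N$.

*Proof.* The Cauchy–Schwarz inequality on exterior powers gives
$$|D_N(\varphi)|^2\le D_N(LL^*)\,D_N((CR)^*CR).$$
It therefore suffices to prove
$$\log D_N(h^*h)\le N\int\log|\det h|^2+O(\log N) \tag{4}$$
when $h$ is smooth and invertible off the $z_j$ and has the form $C_j|\theta|^{Q_j}R_j$ near $z_j$.

We may multiply $R$ by $\exp(s\sum\ell_j)$ and $L$ by its inverse, for small real $s$. So, locally in $t$, we may assume that no exponent has real part in $\frac12+\mathbb Z$. All the estimates below are locally uniform in $t$.

*Step 1: all exponents satisfy $|\operatorname{Re}|<\alpha<1/2$.* Let $w=h^*h$ and let $\mathcal F_N$ be the Fejér kernel. Normalized Dirichlet kernels centred at $N$ equally spaced points form an orthonormal basis of the scalar polynomials of degree $<N$. In this basis the diagonal blocks of $T_N(w)$ are values of $\mathcal F_N*w$. Fischer's inequality, averaged over rotations of the points, gives
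$$\log D_N(w)\le N\int\log\det(\mathcal F_N*w).$$
Apply $\log\det S\le\operatorname{tr}(S-I)$ to $S=w^{-1/2}(\mathcal F_N*w)w^{-1/2}$ and symmetrize. With $g=h(\theta')h(\theta)^{-1}$, we get
$$\log D_N(w)-N\int\log\det w\le\frac12\iint N\mathcal F_N(\theta-\theta')\,\|g^*-g^{-1}\|_{HS}^2 .$$

Now $N\mathcal F_N(x)\lesssim\min(N^2,x^{-2})$ and $h^{\pm1}\in L^2$. So the region away from the points $(z_j,z_j)$ contributes $O(1)$. Near such a point, assume by symmetry that $|\theta'|\le|\theta|$.

- If $|\theta-\theta'|\le|\theta|/2$, then $\|g^*-g^{-1}\|\lesssim|\theta-\theta'|/|\theta|$, because $\|h'h^{-1}\|\lesssim1/|\theta|$.
- Otherwise $|\theta-\theta'|\asymp|\theta|$, and $\|g^{\pm1}\|\lesssim|\theta/\theta'|^\alpha+|\theta||\theta\theta'|^{-\alpha}\lesssim|\theta/\theta'|^\alpha$.

In both cases the $\theta'$ integral is $O(\min(N^2|\theta|,1/|\theta|))$. Integration in $\theta$ gives (4).

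*Step 2: larger exponents.* Let $\mathsf p$ be the spectral projection of $Q_j$ for $\operatorname{Re}>1/2$. Put
$$e(z)=I-(z/z_j)R_j(0)^{-1}\mathsf pR_j(0),\qquad \tilde h=he^{-1}.$$
The function $\theta^{\mathsf p}R_je^{-1}$ is smooth and invertible at $0$. So $\tilde h$ has the same form as $h$, with $Q_j-\mathsf p$ in place of $Q_j$. Also $\int\log|\det e|=0$.

Multiplication by $e$ maps the polynomials of degree $<N$ onto a subspace of codimension $m$ in those of degree $\le N$. By eigenvalue interlacing,
$$D_N(h^*h)\le D_N(e^*e)\,D_{N+1}(\tilde h^*\tilde h)\,\lambda_{\min}\big(T_{N+1}(\tilde h^*\tilde h)\big)^{-m}.$$
The matrix $T_N(e)$ is unipotent and its inverse has norm $O(N)$. The difference $T_N(e^*e)-T_N(e)^*T_N(e)$ is bounded and has rank at most $m$. Hence $D_N(e^*e)=O(N^{2m})$.

A polynomial $f$ of degree $<N$ satisfies $|f|^2\le N\|f\|_2^2$. So at least half of its $L^2$ mass lies at distance $\gtrsim1/N$ from the $z_j$, and
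$$\|\tilde hf\|_2\gtrsim N^{-c}\|f\|_2 . \tag{5}$$
Thus (4) for $\tilde h$ implies (4) for $h$. Finitely many such steps reduce the problem to Step 1. ∎

## 4. Complete expansions propagate

Let $S$ be a connected open Riemann surface. Fix a list of pairs $(\omega_i,\lambda_i)$, $i\ge1$, with repetitions allowed. Assume that $|\omega_i|=1$, that each $\lambda_i$ is holomorphic on $S$, and that $\operatorname{Re}\lambda_i\to-\infty$ locally uniformly.

Let $\mathcal V_d(t)$ be the span of the sequences $\omega^NN^\lambda\log^lN$, where $l$ is less than the number of $i\le d$ with $(\omega_i,\lambda_i(t))=(\omega,\lambda)$. A sequence $f_N(t)$ *has an expansion at $t$* if, for every $K$, it lies within $O(N^{-K})$ of an element of some $\mathcal V_d(t)$.

**Proposition 5.** Let $f_N$ be holomorphic on $S$ and locally uniformly of polynomial growth in $N$. If $f_N$ has an expansion at every point of a nonempty open set, then it has one at every point of $S$. The coefficient of $\omega_1^NN^{\lambda_1(t)}$ is holomorphic wherever the pair $(\omega_1,\lambda_1(t))$ is not repeated in the list.

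No uniformity is assumed in the given expansions.

*Proof.* Fix $t_1\in S$. Choose a closed disc $\Delta\not\ni t_1$ in the given open set, and a smoothly bounded domain $U\Subset S$ containing $\Delta$ and $t_1$. Choose $c\geq0$ with $|f_N|\lesssim N^c$ on $\overline U$. Given $K$, choose $d$ so that $\operatorname{Re}\lambda_i<-K$ on $\Delta$ for all $i>d$.

For large $X$, use the norm $\|f\|_X^2=X^{-1}\sum_{X\le N\le4X}|f_N|^2$. For each $\omega$, take the solutions $y(u)$ of
$$\prod_{i\le d,\ \omega_i=\omega}(\partial_u-\lambda_i(t))\,y=0$$
whose Cauchy data at $0$ are the unit vectors. The sequences $\omega^Ny(\log(N/X))$ form a basis $e_1,\dots,e_d$ of $\mathcal V_d(t)$, holomorphic in $t$.

Their Gram matrix converges as $X\to\infty$, uniformly on $\overline U$, to a positive definite matrix. This follows from Riemann sums for equal $\omega$, and from summation by parts for different $\omega$. The same holds on the window $[2X,4X]$. In particular,
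$$\operatorname{dist}_X(f,\mathcal V_d(t))\asymp\|f\wedge e_1\wedge\dots\wedge e_d\|_X .$$

The function $u_X=\log\|f\wedge e_1\wedge\dots\wedge e_d\|_X/\log X$ is subharmonic in $t$. It is at most $c+o(1)$ on $\overline U$, and $\limsup u_X\le-K$ at each point of $\partial\Delta$. Let $\varpi(t)>0$ be the harmonic measure of $\partial\Delta$ in $U\setminus\Delta$. Fatou's lemma gives
$$\limsup_{X\to\infty}u_X(t)\le c-K\varpi(t).$$
Neither $c$ nor $\varpi$ depends on $K$. So, given $K'$, we can choose $K$ and $d$ such that
$$\operatorname{dist}_X(f,\mathcal V_d(t))=O(X^{-K'})$$
near $t_1$. By Hartogs' lemma this holds uniformly. We take $K'$ different from all the numbers $-\operatorname{Re}\lambda_i(t_1)$.

For $X=2^k$, define $g_k(t)\in\mathcal V_d(t)$ by requiring $f(t)-g_k(t)\perp\mathcal V_d(t_1)$. For large $k$, on a fixed neighbourhood of $t_1$, this is well defined and holomorphic, and $\|f-g_k\|_{2^k}=O(2^{-kK'})$. Comparing on the overlap of two windows, we see that $g_{k+1}-g_k$ has coordinates $O(2^{-kK'})$ in the basis for $X=2^k$.

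At $t_1$, the $(\omega,\lambda)$ component of $g_{k+1}-g_k$ at $N\asymp2^n$ is therefore
$$O\big(2^{-nK'}\,2^{(n-k)(K'+\operatorname{Re}\lambda)}(1+|n-k|)^d\big).$$
If $\operatorname{Re}\lambda>-K'$, sum over $k\ge n$. This component of $g_n$ converges, with error $O(N^{-K'})$. If $\operatorname{Re}\lambda<-K'$, sum over $k<n$. This component of $g_n$ is itself $O(N^{-K'})$. This proves the expansion at $t_1$.

Finally, suppose the first pair is not repeated at $t_1$. The coefficient of $\omega_1^N(N/X)^{\lambda_1}$ is then a linear function of the coordinates, holomorphic near $t_1$ and independent of $X$. For large $K'$, the coefficients of $\omega_1^NN^{\lambda_1}$ in $g_k(t)$ therefore converge uniformly near $t_1$. ∎

## 5. Symbols near the identity

**Proposition 6.** Fix a family. For all small $t\neq0$, the expansion (3) holds for $\varphi_t$. The $p_{\nu,0}$ are constants, and $\deg p_{\nu,\gamma}$ is bounded in terms of $\gamma$ and the family. For the representation $\nu_0$ given by principal logarithms, $p_{\nu_0,0}\ne0$.

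Throughout this section $\varphi=\varphi_t$. The required smallness of $t$ does not depend on the order of the expansion.

### 5.1. Factorization

**Lemma 7.** For small $t$, all $T_N(\varphi)$ are invertible and $\|T_N(\varphi)^{-1}\|=O(N)$. Moreover
$$\varphi=u_-u_+=v_+v_-,\qquad u_-(\infty)=I,$$
where the factors and their inverses lie in the Hardy space $H^{12}$ of the inside ($+$) or outside ($-$) of $\mathbb T$.

*Proof.* The operator $R\Pi_+R^{-1}-\Pi_+$ has kernel $(R(z)R(z')^{-1}-I)/(1-z/z')$. Near $(z_j,z_j)$ this is bounded by a constant times
$$\frac{\max(|\theta/\theta'|,|\theta'/\theta|)^\epsilon-1}{\big||\theta|-|\theta'|\big|}+\epsilon|\theta\theta'|^{-\epsilon},\qquad\epsilon=O(|t|).$$
Elsewhere it tends to $0$ with $t$ in every $L^p(\mathbb T^2)$, $p<\infty$. By Schur's test for homogeneous kernels, the operator norm on $L^2$ and on $L^{24}$ tends to $0$. The same holds with $R$ replaced by $L^{-1}$, $L^T$ or $(R^T)^{-1}$.

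Since $\Pi_N=\Pi_+-z^N\Pi_+z^{-N}$, the operators $R\Pi_NR^{-1}$ and $L^{-1}\Pi_NL$ are close to $\Pi_N$, uniformly in $N$. If $f=\Pi_Nf$, it follows that $L^{-1}T_N(\varphi)f=(L^{-1}\Pi_NL)CRf$ lies within $\frac12\|Rf\|_2$ of $Rf$. Hence $\|f\|_1\lesssim\|T_N(\varphi)f\|_\infty$. This proves the first claim.

The operator $CR\Pi_+R^{-1}+L^{-1}\Pi_-L$ is close to $I$ on $L^{24}$. Applying its inverse to $L^{-1}$ gives a relation $\varphi f_+=u_-$, with $f_+,u_-\in H^{12}$ and $u_-(\infty)=I$. The same argument for $\varphi^T$, with $\Pi_\pm$ interchanged and right side $-C^TL^T$, gives $f_-\varphi=u_+$ with $f_-(\infty)=I$.

Now $f_-u_-=u_+f_+$, and the two sides lie in opposite Hardy spaces. So both equal $I$. Applying this factorization to $\varphi^T$ and transposing gives $v_\pm$. ∎

### 5.2. The factors near a singularity

Fix $j$ and omit it from the notation. Put $\sigma=\operatorname{sgn}\theta$ and $\zeta_\pm=\mp i\theta=|\theta|e^{\mp i\pi\sigma/2}$. Powers of $\zeta_+$ extend holomorphically inside the circle, and powers of $\zeta_-$ extend outside.

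Let $J_\sigma=e^{-i\pi\sigma P/2}C^\sigma e^{i\pi\sigma Q/2}$. Define small matrices $A,B$ by
$$\begin{aligned}e^{2\pi iA}&=e^{-i\pi Q/2}(C^+)^{-1}e^{i\pi P}C^-e^{-i\pi Q/2}=J_+^{-1}J_-,\\ e^{2\pi iB}&=e^{i\pi Q/2}(C^+)^{-1}e^{-i\pi P}C^-e^{i\pi Q/2}.\end{aligned} \tag{6}$$
Their eigenvalues form $\nu_0$, and they are diagonalizable for small $t\ne0$. With $J=J_+e^{i\pi A}$ we have $J_\sigma=J\zeta_-^{-A}\zeta_+^A$.

There are formal series $U_\pm=I+\sum_{\gamma>0}\zeta_\pm^\gamma p^\pm_\gamma(\log\zeta_\pm)$ such that
$$e^{-i\pi\sigma P/2}C(\theta)e^{i\pi\sigma Q/2}\sim U_-J_\sigma U_+\qquad(\sigma=\pm).$$
Indeed, put $\mathsf D=\gamma+d/d\log|\theta|$. At order $\gamma$, the equation prescribes $p_\gamma^-+e^{-i\pi\sigma\mathsf D}J_\sigma p_\gamma^+J_\sigma^{-1}$ for both signs $\sigma$, in terms of lower orders. Eliminating $p_\gamma^-$ leaves
$$\big(e^{2\pi i\mathsf D}-\operatorname{Ad}(J_-^{-1}J_+)\big)p_\gamma^+=\text{a known polynomial}.$$
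For a scalar $c$, the operator $e^{2\pi i\mathsf D}-c$ is surjective on polynomials, with a loss of at most one degree. Triangularizing $\operatorname{Ad}(J_-^{-1}J_+)$ therefore solves the equation, with degrees bounded independently of $t$.

Fix $k$. Truncate $U_\pm$ at high order, and let $L^0,R^0$ be high-order Taylor polynomials of $L_j,R_j$. Put
$$u_-^0=L^0\zeta_-^PU_-J\zeta_-^{-A},\qquad u_+^0=\zeta_+^AU_+\zeta_+^QR^0 .$$
Then $\Xi=(u_-^0)^{-1}\varphi(u_+^0)^{-1}$ is of class $C^{k+1}$ near $0$, and $\Xi(0)=I$. Extend its germ to a $C^{k+1}$ loop uniformly close to $I$. Such a loop has a canonical factorization $\Xi_-\Xi_+$ with invertible $C^k$ factors [CG].

Near $z_j$ we have
$$u_+(u_+^0)^{-1}\Xi_+^{-1}=u_-^{-1}u_-^0\Xi_-.$$
The two sides and their inverses are locally of class $H^1$ on opposite sides of the circle. They therefore extend to a holomorphic invertible function near $z_j$.

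The same argument applies to $v_\pm$, with $\zeta_\pm$ interchanged. We obtain
$$u_+=F\,\zeta_+^AU_+\zeta_+^QR^0,\qquad v_-=H\,\zeta_-^{-B}V_-\zeta_-^QR^0 .$$
Here $F,H$ are invertible and $C^k$, and $V_-$ is a finite sum of the same type as $U_-$. At regular points, the same argument shows that the factors are smooth.

Near $z_j$, the function $\log\det u_++\log\det u_-$ equals $\operatorname{tr}(P+Q)\log|\theta|-i\pi\sigma\beta_j$ plus a continuous function. Taking its mean gives
$$G:=G_{\nu_0}=\det u_+(0).$$

Now put $\rho=v_-u_+^{-1}$. Near $z_j$,
$$\rho=H\zeta_-^{-B}V_-e^{i\pi\sigma Q}U_+^{-1}\zeta_+^{-A}F^{-1}.$$
Replace $F,H$ by their Taylor polynomials. This changes $\rho^{\pm1}$ by $C^{k-1}$ functions.

Let $\Sigma$ be the disjoint union of $r$ copies of a short interval $(0,\delta)$. On the $j$-th copy put $w=z_je^x$, $y=z_je^{-x}$, and
$$\mathsf F_w=F(-ix)x^{A},\quad\mathsf F_y=F(ix)x^{A},\quad\mathsf H_w=H(-ix)x^{-B},\quad\mathsf H_y=H(ix)x^{-B}.$$
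In the Fourier integrals of $\rho^{\pm1}$, rotate the two half-lines at each $z_j$ to $\theta=\mp ix$. For any given $K$, if $k$ is large, we obtain as $n\to+\infty$
$$\begin{aligned}\rho_n&=\int_\Sigma w^{-n}\,\mathsf H_w\,\mu\,\mathsf F_w^{-1}dx+O(n^{-K}),\\ (\rho^{-1})_{-n}&=\int_\Sigma y^n\,\mathsf F_y\,\tilde\mu\,\mathsf H_y^{-1}dx+O(n^{-K}).\end{aligned} \tag{7}$$
Here $\mu,\tilde\mu$ are polyhomogeneous. In the first rotation $(\zeta_-,\zeta_+)$ becomes $(x,xe^{-i\pi\sigma})$, and in the second it becomes $(xe^{i\pi\sigma},x)$. Hence
$$\mu(0)=\frac{e^{i\pi Q}e^{i\pi A}-e^{-i\pi Q}e^{-i\pi A}}{2\pi i},\qquad\tilde\mu(0)=\frac{e^{i\pi Q}e^{-i\pi B}-e^{-i\pi Q}e^{i\pi B}}{2\pi i}. \tag{8}$$
Both tend to $0$ with $t$.

### 5.3. The ratio of consecutive determinants

For matrix functions $\xi,\eta\in L^2(\Sigma)$, define
$$h_-(z)=I-\int_\Sigma\frac{y^{N+1}\,\mathsf F_y\tilde\mu\eta}{z-y}\,dx,\qquad h_+(z)=-\int_\Sigma\frac{w^{1-N}\,\mathsf H_w\mu\xi}{w-z}\,dx .$$
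We impose $h_-(w)=\mathsf F_w\xi$ and $h_+(y)=\mathsf H_y\eta$. These conditions read
$$\mathcal T_N\binom\xi\eta=\binom{\mathsf F_w^{-1}}0,\qquad\mathcal T_N=I+\mathcal C\mathcal W_N,\qquad\mathcal W_N=\begin{pmatrix}0&y^N\tilde\mu\\w^{-N}\mu&0\end{pmatrix}, \tag{9}$$
where $\mathcal C$ has kernel
$$\mathcal C(x,x')=\operatorname{diag}\left(\frac{\mathsf F_w(x)^{-1}\mathsf F_y(x')}{w/y'-1},\ \frac{\mathsf H_y(x)^{-1}\mathsf H_w(x')}{1-y/w'}\right).$$

Put $\Theta=\operatorname{diag}(A_j,-B_j)$ on the $j$-th copy. Then $\mathcal C=\mathcal C^0+\mathcal C^1$, where $\mathcal C^0$ acts on each copy separately and
$$\mathcal C^0(x,x')=\frac{(x'/x)^\Theta}{x+x'},\qquad\mathcal C^1(x,x')=\sum_{p,q\ge0}x^{p-\Theta}\,\Lambda_{pq}\,x'^{\,q+\Theta}.$$
The series $\sum\Lambda_{pq}x^px'^q$ converges near $(0,0)$, because the pole at $x+x'=0$ has been removed. The matrices $\Lambda_{pq}$ couple different $j$, but they do not couple $\xi$ with $\eta$.

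The operator $\mathcal C^0$ is bounded on $L^2(0,\infty)$, uniformly for small $t$. The trace norm of $\mathcal C^1$ tends to $0$ with $\delta$. Take $t$ small, and then $\delta$ small depending on $t$ and $K$. By (8), the operators $\mathcal C\mathcal W_N$ and $\mathcal C^0\mathcal W_N$ then have norm at most $1/2$. So (9) has a solution that is bounded uniformly in $N$.

**Lemma 8.** $\displaystyle G\,\frac{D_{N-1}}{D_N}=\det\Big(I+\int_\Sigma y^N\mathsf F_y\tilde\mu\eta\,dx\Big)+O(N^{4-K}).$

*Proof.* The densities defining $h_\pm$ are bounded in $L^{3/2}$. By Hilbert's inequality, $h_\pm$ are bounded in $H^{3/2}$. By Hölder's inequality, their $l$-th coefficients are $O(|l|^{-1/3})$. Put
$$f=u_+^{-1}h_-+z^Nv_-^{-1}h_+ .$$
Then $\varphi f=u_-h_-+z^Nv_+h_+$, so $\Pi_N\varphi f=I$. Also
$$u_+f=h_-+z^N\rho^{-1}h_+,\qquad z^{-N}v_-f=z^{-N}\rho h_-+h_+ .$$

Insert (7) into the Fourier coefficients of these two functions. By (9), the main terms cancel in $e_-=\Pi_-(u_+f)$ and in $e_+=\Pi_+(z^{-N}v_-f)$. So $\|e_\pm\|_\infty=O(N^{2-K})$. In the same way,
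$$(u_+f)_0=I+\int_\Sigma y^N\mathsf F_y\tilde\mu\eta\,dx+O(N^{1-K}).$$

We have $\Pi_-f=\Pi_-(u_+^{-1}e_-)$ and $\Pi_+(z^{-N}f)=\Pi_+(v_-^{-1}e_+)$. Hence $\|f-\Pi_Nf\|_2=O(N^{2-K})$. Since $\varphi\in L^2$, Lemma 7 gives
$$(T_N(\varphi)^{-1})_{00}=f_0+O(N^{4-K})=u_+(0)^{-1}(u_+f)_0+O(N^{4-K}).$$
By Jacobi's identity, the left side has determinant $D_{N-1}/D_N$. ∎

Let $\Delta=\operatorname{diag}(w,1)$. The only nonzero block of $\Delta\mathcal T_{N-1}\Delta^{-1}-\mathcal T_N$ is the upper right one. Its kernel is $\mathsf F_w(x)^{-1}\mathsf F_y(x')\,y'^N\tilde\mu(x')$, of rank at most $m$. By (9), the determinant in Lemma 8 is therefore $\det(\Delta\mathcal T_{N-1}\Delta^{-1}\mathcal T_N^{-1})$.

Put $\mathcal T_N^0=I+\mathcal C^0\mathcal W_N$ and $\Phi_N=\det(\mathcal T_N(\mathcal T_N^0)^{-1})$. We conclude that
$$G\,\frac{D_{N-1}}{D_N}=\frac{\Phi_{N-1}}{\Phi_N}\det\big(\Delta\mathcal T^0_{N-1}\Delta^{-1}(\mathcal T_N^0)^{-1}\big)+O(N^{4-K}). \tag{10}$$

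### 5.4. Expansion of the two factors

Let $Z=\operatorname{diag}(z_j,1)$ on the $j$-th copy. It commutes with $\mathcal C^0$, and $\mathcal W_N=Z^N\mathcal U_NZ^{-N}$, where
$$\mathcal U_s=e^{-sx}\begin{pmatrix}0&\tilde\mu\\\mu&0\end{pmatrix}\qquad(s\ge1).$$
Define matrices, block diagonal in $j$, by
$$\mathcal G_{pq}(s)=\int_0^\delta x^{p+\Theta}\big[\mathcal U_s(I+\mathcal C^0\mathcal U_s)^{-1}x^{q-\Theta}\big](x)\,dx .$$
The substitution $x\to x/s$ preserves $\mathcal C^0$. It gives
$$\mathcal G_{pq}(s)=s^{-p-\frac12-\Theta}\,g_{pq}(s)\,s^{-q-\frac12+\Theta},\qquad g_{pq}(s)\sim g_{pq}^0+\sum_{\gamma>0}s^{-\gamma}g^\gamma_{pq}(\log s), \tag{11}$$
with polynomials $g_{pq}^\gamma$.

To justify the expansion, write the rescaled $\mathcal U_s$ as $e^{-x/2}\mathcal V_s$, extended by zero for $x>s\delta$. Since $\mu,\tilde\mu$ are polyhomogeneous, $\mathcal V_s$ has an expansion of this type in $L^\infty(0,\infty)$. The rescaled operator in brackets is
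$$e^{-x/4}\,\mathcal V_s\big(I+e^{-x/4}\mathcal C^0e^{-x/4}\mathcal V_s\big)^{-1}e^{-x/4}.$$
Its middle factor has such an expansion in operator norm, and (11) follows.

**The local factor.** Conjugate $I+\mathcal C^0\mathcal U_s$ by $\operatorname{diag}(e^{-sx},1)$. Only the upper right block of the result depends on $s$. Its kernel is
$$\frac{e^{-s(x+x')}(x'/x)^A\tilde\mu(x')}{x+x'},$$
whose $s$-derivative has finite rank. The formula for the derivative of a determinant gives
$$\det\big(\Delta\mathcal T^0_{N-1}\Delta^{-1}(\mathcal T_N^0)^{-1}\big)=\exp\int_{N-1}^N\psi(s)\,ds, \tag{12}$$
where $\psi(s)$ is the trace of the $\xi\xi$ block of $\mathcal G_{00}(s)$. By (11),
$$\psi(s)\sim\frac{\psi_0}s+\sum_{\gamma>0}s^{-1-\gamma}\psi_\gamma(\log s). \tag{13}$$
We show in §5.5 that $\psi_0=-\Omega_{\nu_0}$.

**The interaction factor.** We have $\Phi_N=\det(I+\mathcal C^1\mathcal W_N(\mathcal T_N^0)^{-1})$. Move the two outer weights $e^{-Nx/4}$ found above onto $\mathcal C^1$. The terms of $\mathcal C^1$ with $\max(p,q)\ge K$ then have total trace norm $O(N^{-K})$. So, with finite block matrices indexed by $p,q<K$,
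$$\Phi_N=\det\big(I+\Lambda\,Z^N\mathcal G(N)Z^{-N}\big)+O(N^{-K}).$$
By the Cauchy–Binet formula, this determinant is
$$\sum_{|\mathcal I|=|\mathcal J|}\det\Lambda[\mathcal J,\mathcal I]\ \det\big(Z^N\mathcal G(N)Z^{-N}\big)[\mathcal I,\mathcal J]. \tag{14}$$

Use eigenbases of the $A_j$ and $B_j$. An index then consists of a Taylor order and a *colour*, that is, an eigenvector of $\Theta$. The eigenvalue $\vartheta$ of a colour is $a_{jk}$ or $-b_{jk}$.

Suppose $\mathcal I$ has $u$ indices of a given colour and $\mathcal J$ has $v$. Put $d=u-v$. The Taylor orders within each of these two sets are distinct. By (11), the colour contributes a power of $N$ with exponent
$$-\sum_{\mathcal I}(p+\tfrac12+\vartheta)-\sum_{\mathcal J}(q+\tfrac12-\vartheta)\ \in\ -\frac{u^2+v^2}2-d\vartheta-\mathbb Z_{\ge0}\ \subset\ -\frac{(\vartheta+d)^2-\vartheta^2}2-\mathbb Z_{\ge0}.$$

Set $n_{jk}=d$ for the colours of $A_j$, and $\tilde n_{jk}=-d$ for those of $B_j$. A nonzero term of (14) satisfies two constraints.

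- Since $\mathcal G$ is block diagonal in $j$, we have $\sum_kn_{jk}=\sum_k\tilde n_{jk}$ for each $j$.
- Since $\Lambda$ does not couple $\xi$ with $\eta$, we have $\sum_{j,k}n_{jk}=0$.

Thus $\mathbf n\in\mathcal L$. The phase of the term is $\prod z_j^{Nn_j}$. Up to $O(N^{-K})$, therefore, $\Phi_N$ is a finite sum
$$\sum_{\mathbf n\in\mathcal L}\Big(\frac{G_{\nu_0+\mathbf n}}{G}\Big)^NN^{\Omega_{\nu_0+\mathbf n}-\Omega_{\nu_0}}\Big(c_{\mathbf n}+\sum_{\gamma>0}N^{-\gamma}c_{\mathbf n,\gamma}(\log N)\Big),\qquad c_{\mathbf 0}=1. \tag{15}$$
Since $\Theta$ is small, $\Phi_N\to1$. Multiplying the relations (10) and using (12), we get
$$D_N=c\,G^N\,\Phi_N\,\exp\Big(-\int_1^N\psi\Big)\,\big(1+O(N^{5-K})\big),\qquad c\ne0 .$$

Here $K$ is arbitrary. Each coefficient of order $\gamma$ is a finite sum of products of coefficients from §5.2 whose orders add up to at most $\gamma$. So its degree in $\log N$ is bounded independently of $t$ and $K$. Together with (13) and (15), this proves Proposition 6 once $\psi_0$ is computed.

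### 5.5. The exponent

The constant $\psi_0$ is a sum over $j$. Consider one summand. Write $\mathcal C^0=\operatorname{diag}(\mathcal A,\mathcal B)$, and let $\mu,\tilde\mu$ now denote the constants (8). By the Neumann series, the summand is
$$-\sum_{p\ge1}\int_{(0,\infty)^{2p}}(x_1+x_2)\,e^{-\sum x_l}\,k_p(x)\,dx,$$
where
$$k_p=\operatorname{tr}\big[\mathcal A(x_1,x_2)\tilde\mu\,\mathcal B(x_2,x_3)\mu\cdots\mathcal B(x_{2p},x_1)\mu\big].$$

By cyclic symmetry we may replace $x_1+x_2$ by $\frac1p\sum x_l$. The function $k_p$ is homogeneous of degree $-2p$. Integrating over the overall scale therefore leaves $1/p$ times the trace of the kernel of $(\mathcal A\tilde\mu\mathcal B\mu)^p$ at $(1,1)$.

On $x^{-1/2+i\tau}$, the operator $\mathcal A\tilde\mu\mathcal B\mu$ acts by the matrix
$$\kappa(\tau)=\pi^2\,[\cos\pi(A+i\tau)]^{-1}\,\tilde\mu\,[\cos\pi(B-i\tau)]^{-1}\mu .$$
By Mellin inversion, the summand is $\frac1{2\pi}\int_{\mathbb R}\log\det(I-\kappa(\tau))\,d\tau$.

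Put $\mathsf a=e^{i\pi A}$, $\mathsf b=e^{i\pi B}$, $\mathsf q=e^{i\pi Q}$ and $\lambda=e^{-\pi\tau}$. Multiplying out and using (8) gives
$$2\begin{pmatrix}\cos\pi(A+i\tau)&\pi\tilde\mu\\\pi\mu&\cos\pi(B-i\tau)\end{pmatrix}=\begin{pmatrix}\lambda&\lambda^{-1}\\-i\mathsf q&i\mathsf q^{-1}\end{pmatrix}\begin{pmatrix}\mathsf a&i\lambda^{-1}\mathsf q^{-1}\mathsf b\\\mathsf a^{-1}&-i\lambda\mathsf q\mathsf b^{-1}\end{pmatrix}.$$
The first factor has determinant $\det(2i\cos\pi(Q-i\tau))$. The second has determinant
$$(-i)^m\det(\mathsf a\mathsf q\mathsf b^{-1})\,\det\big(\lambda+\lambda^{-1}\mathsf a^{-2}\mathsf q^{-1}\mathsf b^2\mathsf q^{-1}\big).$$

By (6),
$$\mathsf a^{-2}\mathsf q^{-1}\mathsf b^2\mathsf q^{-1}=e^{i\pi Q/2}(C^-)^{-1}e^{-2\pi iP}C^-e^{-i\pi Q/2},\qquad \operatorname{tr}(A+Q-B)=\operatorname{tr}P.$$
So the second determinant is $\det(-2i\cos\pi(P+i\tau))$, and
$$\det(I-\kappa(\tau))=\frac{\det\cos\pi(P+i\tau)\ \det\cos\pi(Q-i\tau)}{\det\cos\pi(A+i\tau)\ \det\cos\pi(B-i\tau)} .$$

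For small $c$, differentiation in $c$ shows that
$$\lim_{T\to\infty}\int_{-T}^T\log\frac{\cos\pi(c\pm i\tau)}{\cosh\pi\tau}\,d\tau=-\pi c^2 .$$
The summand is thus $-\frac12\operatorname{tr}(P^2+Q^2-A^2-B^2)$. Hence $\psi_0=-\Omega_{\nu_0}$, and Proposition 6 is proved. ∎

## 6. Proofs of the theorems

### Theorem 1(a) and (b)

Choose a family ending at $\varphi$. The eigenvalues of the $M_j(t)$ and $\tilde M_j(t)$ are holomorphic on a connected finite branched cover of a neighbourhood of $[0,1]$. Let $S$ be its universal cover, and lift $[0,1]$ to $S$.

The logarithms that vanish at the initial point define a holomorphic array $\nu(t)$ on $S$. By continuity, $\nu(t)$ is a representation of $\varphi_t$. The functions $G_{\nu(t)}$ and $\Omega_{\nu(t)+\mathbf n}$ are holomorphic.

Apply Proposition 5 to $f_N=D_N(\varphi_t)/G_{\nu(t)}^N$ and the list
$$\Big(\prod_jz_j^{n_j},\ \Omega_{\nu(t)+\mathbf n}-\gamma\Big),\qquad\mathbf n\in\mathcal L,\quad\gamma\in\Gamma .$$
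List each pair with $\gamma=0$ once. Repeat the others as often as the degree bounds of Proposition 6 require.

Propositions 4 and 6 verify the hypotheses. The conclusion at $t=1$ is (a). Exponents of maximal real part occur only for $\gamma=0$ and dominant representations, which gives (b).

### Theorem 1(c)

The pair with $\mathbf n=0$ and $\gamma=0$ is not repeated at $t=0$. It is therefore repeated only on a discrete subset of $S$. On the connected complement, its coefficient is holomorphic by Proposition 5. It is not identically zero by Proposition 6.

It remains to show that every representation occurs as $\nu(1)$ for some family, up to renumbering. The representations form a covering space of $\mathcal D'$. If this space is connected, some path from the trivial datum to that of $\varphi$ carries $0$ to the given representation and lies in $\mathcal D'$ except at its ends. Any sufficiently close family does the same.

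To prove connectedness, take a base point in $\mathcal D'$ with $Q_j=0$, with $P_j$ and $C$ diagonal, and with $e^{2\pi iP_j}$ of simple spectrum. Among such data the logarithms of the diagonal jumps vary independently. The hyperplanes on which two eigenvalues of $M_j$ meet are distinct from those for $\tilde M_j$. We use two kinds of loops.

1. Multiply the $k$-th diagonal entry of $C$ on one arc by $e^{2\pi is}$, $0\le s\le1$, perturbing the loop within diagonal data so that it stays in $\mathcal D'$. This adds $1$ to $a_{jk}$ and $b_{jk}$ at one end of the arc and subtracts $1$ at the other.
2. Given $n\in\mathbb Z$, move through diagonal data close to a generic point of the hyperplane $a_{jk}-a_{jl}=n$. Exchange the two nearby eigenvalues of $M_j$ by a small loop in $C_j^-$, on which their block is a scalar times $\left(\begin{smallmatrix}1&\epsilon\\\epsilon e^{2\pi is}&1\end{smallmatrix}\right)$. All other eigenvalues of $M_j,\tilde M_j$ stay simple and return to themselves. Retracing the path, we have changed $(a_{jk},a_{jl})$ by $(-n,n)$ and nothing else. The same construction works for $(b_{jk},b_{jl})$.

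These shifts generate $\mathcal L$, so the covering space is connected. ∎

### Theorem 2

We can choose the datum with $L=R^*$ and $\operatorname{Re}C\ge c>0$. Put
$$\varphi_t=e^{Y^*}\exp\Big(t\sum\ell_jQ_j^*\Big)\big((1-t)I+tC\big)\exp\Big(t\sum\ell_jQ_j\Big)e^Y .$$
For $t\in[0,1]$, the matrices $J_\pm$ of §5.2 have positive definite real part. So $J_+^{-1}J_-$, and hence $M_j$, has no eigenvalue in $(-\infty,0]$. The same holds for $\tilde M_j$.

On a complex neighbourhood of $[0,1]$, the principal logarithms therefore satisfy $|\operatorname{Re}a_{jk}|,|\operatorname{Re}b_{jk}|\le\frac12-\varepsilon_0$ for some $\varepsilon_0>0$. By continuity from $t=0$ they form a representation. It is the only dominant one, with a uniform gap. Its $G(t)$ and $\Omega(t)$ are holomorphic.

By Theorem 1, there is $\varepsilon>0$ such that, for each $t$,
$$h_N(t):=D_N(\varphi_t)\,G(t)^{-N}N^{-\Omega(t)}=E(t)+O(N^{-2\varepsilon}).$$
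The subharmonic functions $k^{-1}\log\max_{2^k\le N\le2^{k+1}}|h_N-h_{2^k}|$ are locally uniformly bounded above, by Proposition 4. Hartogs' lemma gives $h_N=E+O(N^{-\varepsilon})$ locally uniformly. So $E$ is holomorphic. Moreover $E(0)\ge1$, by Szegő's inequality $D_N\ge G^N$ for the positive symbol $\varphi_0$.

Suppose $E(1)=0$. By Rouché's theorem, $D_N(\varphi_t)$ then has a zero $t_N=1+O(N^{-\varepsilon'})$ for some $\varepsilon'>0$. At distance at least $N^{-K}$ from the $z_j$,
$$\varphi_{t_N}=R^*\big(C+O(N^{-\varepsilon'}\log N)\big)R .$$
Let $f\neq0$ be a polynomial of degree $<N$. The remaining arcs contribute $O(N^{1-c'K})\|f\|_2^2$ to $\langle\varphi_{t_N}f,f\rangle$ and to $\|Rf\|_2^2$, where $c'>0$ is independent of $K$. For large $K$ this is $o(\|Rf\|_2^2)$, by (5) applied to $R$.

Hence $\operatorname{Re}\langle T_N(\varphi_{t_N})f,f\rangle\ge\frac c2\|Rf\|_2^2>0$ for large $N$. This contradicts $D_N(\varphi_{t_N})=0$. ∎

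### Theorem 3

The form $\langle\varphi f,f'\rangle$ is bounded and coercive on $\mathcal X$, whose norm is equivalent to $\|Rf\|_2$. Also $R^{\pm1}\in L^2$. By the Lax–Milgram theorem, for each polynomial $p$ there is a unique $f\in\mathcal X$ with $\Pi_+\varphi f=p$. This defines $h_W$.

The Galerkin approximations $T_N(\varphi)^{-1}\Pi_Np$ converge to $f$ in $\mathcal X$, and their norms are $O(\|p\|_\infty)$. So the matrix entries of $\Pi_-\varphi T_N(\varphi)^{-1}\Pi_N$ are uniformly bounded and converge to those of $h_W$.

Since $g^{\pm1}$ are holomorphic in the disc,
$$T_N(g)\,T_N(g^{-1}\varphi)\,T_N(\varphi)^{-1}=I+\Pi_Ng\,\Pi_+g^{-1}\,\Pi_-\varphi\,T_N(\varphi)^{-1}.$$
The entries of $\Pi_+g\Pi_+g^{-1}\Pi_-$ decay exponentially in both indices. By Hadamard's inequality and dominated convergence, the determinant of the right side tends to $\tau_W(g)$, defined by its absolutely convergent series of principal minors.

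The determinant of the left side is $\det g(0)^ND_N(g^{-1}\varphi)/D_N(\varphi)$. The symbol $g^{-1}\varphi$ has the same representations as $\varphi$, with $G$ replaced by $G/\det g(0)$. The theorem follows. ∎
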